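\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathbf i}
\newcommand{\vac}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ni}{\mathfrak N}
\newcommand{\YD}{{}^{\Ni}_{\Ni}\mathcal{YD}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
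\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Lattice construction of all modules]{Lattice construction of all modules for the Feigin--Tipunin vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69, Secondary 17B37, 16T05, 18M15}
\keywords{lattice vertex algebras, screening operators, logarithmic modules, $C_2$-cofiniteness, Nichols algebras, quantum groups}

\begin{abstract}
Adamovi\'c and Milas obtained logarithmic modules for kernels of screening operators by deforming modules for lattice vertex algebras. We show that their construction, once closed under fusion, is complete. Let $\W$ be the joint kernel of screening operators with linearly independent momenta. If $\W$ is simple, then it is $C_2$-cofinite, every indecomposable projective $\W$-module is a direct summand of a fusion product of deformed lattice modules, and the category of $\W$-modules is braided equivalent to the category of Yetter--Drinfeld modules over the Nichols algebra of the screenings. We also prove that the Feigin--Tipunin algebras of all types are simple. This settles the $C_2$-cofiniteness conjecture and the logarithmic Kazhdan--Lusztig conjecture for these algebras. For a simply laced root system with $N$ positive roots, and $p$ at least the Coxeter number, the largest Jordan block of $L(0)$ has size exactly $N+1$.
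\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many irrational vertex algebras are defined as kernels of screening operators on a lattice vertex algebra $V_L$, and one would like to recover their representations from those of $V_L$. Restriction is not enough, since $L(0)$ is semisimple on every $V_L$-module. Adamovi\'c and Milas \cite[Theorems 2.1 and 2.2]{AM2} overcame this by applying Li's operator $\Delta(v,z)$ \cite{Li2} to a screening current $v$ whose modes commute; a related idea appears in \cite{FFHST}. For the triplet algebra $\W(p)$ this gives two of the $2(p-1)$ indecomposable logarithmic modules. They expected that the others could be reached as well \cite[Remark 5.2]{AM2}, and they used their modules to support the conjecture of \cite{FGST} that $\W(p)$ has the representation theory of a small quantum group.

The triplet algebra is now well understood. Nagatomo and Tsuchiya \cite{NT} constructed all of its projective modules, and the braided equivalence with the quantum group was proved in \cite{GN,CLR}. The deformation method has also produced Jordan blocks of size three for other algebras \cite{AM3,ACG}.

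Much less is known for the higher rank analogues $\W(p)_Q$ of the triplet algebra, introduced by Feigin and Tipunin \cite{FT}. They are conjectured to be $C_2$-cofinite, and to have the representation theory of the small quantum group with root lattice $Q$ \cite{FT,AM5,Le1}. The second statement is called the logarithmic Kazhdan--Lusztig conjecture. Sugimoto proved the geometric realization of $\W(p)_Q$ proposed in \cite{FT}, and for $p\ge h^\vee-1$ he obtained its character and its simplicity \cite{Su1,Su2}. The closest work to ours is that of Lentner \cite{Le2}, which builds on \cite{CLR}. He derived the equivalence from three assumptions: $C_2$-cofiniteness, rigidity, and the equality of a Frobenius--Perron dimension with a limit of ratios of characters. In the introduction to \cite{Le2} he also asked whether all twisted $V_L$-modules over a kernel of screenings come from modules over the Nichols algebra, as suggested by \cite{AM2}. McRae \cite{Mc} has recently shown that rigidity follows from $C_2$-cofiniteness for simple self-dual algebras. To our knowledge the other two assumptions have remained open in higher rank.

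In this paper we treat the joint kernel $\W\subset V_L$ of any family of screening operators with linearly independent momenta, and we assume only that $\W$ is simple. Theorem \ref{main} states that $\W$ is $C_2$-cofinite, and that every lattice module with an action of the Nichols algebra $\Ni$ of the screenings deforms to a $\W$-module. The modules of \cite{AM2} come from the smallest nontrivial $\Ni$-modules. Their fusion products with each other and with lattice modules contain all indecomposable projective $\W$-modules as direct summands, and there is a braided equivalence
$$\Rep \W\ \cong\ \YD(\Rep V_L).$$
Simplicity is necessary for such an equivalence. In Theorem \ref{simple} we prove it for the Feigin--Tipunin algebra of every root system, in particular for $\W(p)_Q$ with any $p\ge2$. Both conjectures follow, the second in the form stated in \cite{CLR,Le2}. Finally, Theorem \ref{jordan} determines the largest Jordan block of $L(0)$ for $\W(p)_Q$ when $p\ge h^\vee$.

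The proof of $C_2$-cofiniteness in Section \ref{sec-c2} does not use generators of $\W$. We realize the dual of $\W/C_2(\W)$ inside $V_L$ and bound it by means of a holonomic $D$-module. Simplicity is reduced in Section \ref{sec-simple} to a constant term identity. In Section \ref{sec-cat} the dimension assumption of \cite{Le2} is replaced by an argument of Galois type: the deformed modules generate everything because they detect the subalgebra $\W$. That section relies on McRae's preprint \cite{Mc}. Sections \ref{sec-c2} and \ref{sec-simple} prove $C_2$-cofiniteness and simplicity without any tensor category theory.

\section{Logarithmic modules from several screening operators}\label{sec-setup}

Let $L$ be a positive definite even lattice of rank $\ell$, with dual lattice $L^\circ$, and let $\h=\C\otimes L$. Put
$$V=V_L,\qquad V_\lambda=V_{L+\lambda}\quad(\lambda\in L^\circ),\qquad F_\mu=M(1)\otimes e^\mu\quad(\mu\in\h).$$
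Vectors of $F_\mu$ are said to have \emph{momentum} $\mu$. Up to a nonzero constant, the vertex operator of $e^\gamma$ acts on $F_\mu$ as
\begin{equation}\label{vo}
e^\gamma z^{\la\gamma,\mu\ra}E^-(\gamma,z)E^+(\gamma,z),\qquad
E^\pm(\gamma,z)=\exp\Big(-\sum_{\pm n>0}\frac{\gamma(n)}{n}z^{-n}\Big).
\end{equation}

Fix linearly independent vectors $\beta_1,\dots,\beta_r\in L^\circ$. Let $\varrho$ be the vector in their span with $\frac12\la\beta_i,\beta_i\ra-\la\varrho,\beta_i\ra=1$ for all $i$. We assume that $\varrho\in L^\circ$, so that the conformal weights of $V$ will be integers. For an orthonormal basis $h_1,\dots,h_\ell$ of $\h$, take the conformal vector
$$\omega=\frac12\sum_a h_a(-1)^2\vac+\varrho(-2)\vac .$$
Then $e^\mu$ is primary of weight $\frac12\la\mu,\mu\ra-\la\varrho,\mu\ra$. Define
$$\widetilde Q_i=e^{\beta_i}_0:V\longrightarrow V_{\beta_i},\qquad \W=\bigcap_{i=1}^r\Ker_V\widetilde Q_i .$$
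This is a vertex subalgebra of $V$ containing $\omega$. It is $L$-graded by the spaces $\W^\gamma=\W\cap F_\gamma$. By \eqref{vo}, for $\gamma\in L$ we have
\begin{equation}\label{cone}
e^\gamma\in\W\iff \la\gamma,\beta_i\ra\ge0\ \text{ for all } i.
\end{equation}
This cone has nonempty interior. We can therefore fix a basis $\gamma_1,\dots,\gamma_\ell$ of $\h$, contained in $L$, with $e^{\gamma_j}\in\W$ for all $j$.

Let $\cC=\Rep\W$ be the category of grading-restricted generalized $\W$-modules. A \emph{twisted $V$-module over $\W$} is an object $X$ of $\cC$ with a logarithmic intertwining operator $Y_X$ of type $\binom{X}{V\ X}$ such that $Y_X(\vac,z)=\mathrm{id}$ and
\begin{equation}\label{assoc}
Y_X(a,z_1)Y_X(b,z_2)=Y_X(Y(a,z_1-z_2)b,z_2)\qquad(a,b\in V).
\end{equation}
Here \eqref{assoc} is an equality of matrix coefficients for real $z_1>z_2>z_1-z_2>0$. These objects form a category $\cB$. Those for which $Y_X$ is single-valued are the ordinary $V$-modules. They form the semisimple subcategory $\cP=\Rep V$, whose simple objects are the $V_\lambda$.

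The construction of \cite{AM2} gives one object of $\cB$ for each screening. The module $V_{\beta_i}$ has integral weights, so $V\oplus V_{\beta_i}$ is a vertex operator algebra in which $V_{\beta_i}$ is an ideal of square zero \cite{Li1}. On this algebra put $v=e^{\beta_i}$ and
$$\Delta_i(z)=1+v_0\log z+\sum_{n\ge1}\frac{v_n}{-n}(-z)^{-n}=1+\Res_y\log(z+y)Y(v,y).$$
Let $E_i$ be the space $V\oplus V_{\beta_i}$ with the operators
$$Y_{E_i}(a,z)=Y(\Delta_i(z)a,z),\qquad a\in V.$$

\begin{proposition}\label{Ei}
The space $E_i$ is an object of $\cB$, and there is a non-split exact sequence $0\to V_{\beta_i}\to E_i\to V\to0$ in $\cB$. For $a\in V$, the operator $Y_{E_i}(a,z)$ is single-valued if and only if $\widetilde Q_ia=0$.
\end{proposition}

\begin{proof}
Since $v_mv_n=0$, the operator $\Delta_i$ is the operator $\Delta_{log}$ of \cite{AM2}. By \cite[Theorems 2.1 and 9.1]{AM2}, $E_i$ is a $\W$-module and $Y_{E_i}$ is a logarithmic intertwining operator. The new Virasoro zero mode is $L(0)+v_0$, so $E_i\in\cC$. The commutator formula, together with the square zero condition, gives
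$$\Delta_i(z_2)Y(a,z_0)=Y(\Delta_i(z_2+z_0)a,z_0)\Delta_i(z_2).$$
Hence \eqref{assoc} follows from associativity in $V\oplus V_{\beta_i}$ (compare \cite{Hu2}). Replacing $\log z$ by $\log z+2\pi\ii$ adds $2\pi\ii\,Y(\widetilde Q_ia,z)$ to $Y_{E_i}(a,z)$, and this vanishes only if $\widetilde Q_ia=0$. The exact sequence is clear. It does not split because $\widetilde Q_i\neq0$.
\end{proof}

Suppose that $\W$ is $C_2$-cofinite and of CFT type. Then $\cC$ is a finite abelian braided monoidal category \cite{Hu1}, with product $\boxtimes$ and braiding $c$. Moreover $V$ is a commutative algebra in $\cC$, and $\cB$ is its category of modules \cite{HKL,CKM}. We write $\otimes$ for the tensor product over $V$ in $\cB$. On $\cP$ it is the usual fusion product, so $V_\lambda\otimes V_\mu\cong V_{\lambda+\mu}$ and the self-braiding of $V_\lambda$ is $e^{\pi\ii\la\lambda,\lambda\ra}$.

Let $\Ni$ be the Nichols algebra of the object $\bigoplus_iV_{\beta_i}$ of $\cP$. It is a Hopf algebra in $\cP$ of diagonal type, with braiding matrix
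$$q_{ij}=e^{\pi\ii\la\beta_i,\beta_j\ra}.$$
Its role as the algebra of screenings was found in \cite{ST,Le1}. We write $\Ni\text{-mod}(\cP)$ and $\YD(\cP)$ for its categories of modules and of Yetter--Drinfeld modules in $\cP$. Our main result is the following.

\begin{theorem}\label{main}
Assume that $\W$ is simple.
\begin{itemize}
\item[(i)] $\W$ is self-dual, of CFT type, and $C_2$-cofinite.
\item[(ii)] $\Ni$ is finite-dimensional, and there is a tensor equivalence
$$\Ni\text{\rm-mod}(\cP)\longrightarrow\cB,\qquad M\longmapsto\widetilde M .$$
It is the identity on $V$-modules with trivial $\Ni$-action, and it sends the quotient $V\oplus V_{\beta_i}$ of the regular module to $E_i$.
\item[(iii)] Every indecomposable projective object of $\cC$ is a direct summand of one of the $\W$-modules
\begin{equation}\label{words}
V_\lambda\otimes E_{i_1}\otimes\dots\otimes E_{i_n},\qquad \lambda\in L^\circ,\ n\ge0.
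\end{equation}
Every object of $\cC$ is a submodule, and also a quotient, of a finite direct sum of such modules.
\item[(iv)] There is an equivalence of braided tensor categories $\cC\cong\YD(\cP)$.
\end{itemize}
\end{theorem}

By (ii), $\widetilde M$ has a finite filtration whose associated graded module is the lattice module $M$. Thus the deformation of \cite{AM2} extends from one current with commuting modes to an arbitrary action of $\Ni$, and no other twisted $V$-modules exist.

\begin{remark}
The unit object of $\YD(\cP)$ is simple, so (iv) holds if and only if $\W$ is simple. The algebras $\W(p,p')$ of \cite{AM2} are defined by two proportional momenta and are not covered. We also note that $\widetilde M$ is obtained from the $E_i$ by fusion and by passing to subquotients. We do not give a closed formula for its vertex operators.
\end{remark}

\section{$C_2$-cofiniteness of the vertex algebra $\W$}\label{sec-c2}

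This section proves Theorem \ref{main}(i).

\begin{lemma}\label{selfdual}
Assume that $\W$ has no nonzero proper $L$-graded ideal. Then $\W$ has a nondegenerate invariant bilinear form which pairs $\W^\gamma$ with $\W^{-\gamma}$. Moreover $\W$ is simple and of CFT type.
\end{lemma}

\begin{proof}
Let $\varepsilon\in\W'$ be the coefficient of $\vac$. A vector of $\W$ with momentum zero and weight one has the form $h(-1)\vac$, with $h$ orthogonal to all $\beta_i$. For such $h$ we have $L(1)h(-1)\vac=-2\la\varrho,h\ra\vac=0$. Hence $L(-1)\varepsilon=0$ in the contragredient module $\W'$. By \cite{Li1} there is a module map $\W\to\W'$ sending $\vac$ to $\varepsilon$. It maps $\W^\gamma$ into the dual of $\W^{-\gamma}$, so its kernel is a proper $L$-graded ideal. The map is therefore injective. It is bijective because the weight spaces are finite-dimensional.

If $\W^\gamma$ contains a nonzero vector of weight $n$, then so does $\W^{-\gamma}$. Thus
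$$n\ge\tfrac12(\wt e^\gamma+\wt e^{-\gamma})=\tfrac12\la\gamma,\gamma\ra,$$
and $\W$ is of CFT type. Finally, nondegeneracy shows that $\varepsilon$ is nonzero on every nonzero ideal. Such an ideal therefore contains $\vac$.
\end{proof}

The next lemma is a variant of the finiteness theorems for tensor modules over Lie algebras of vector fields on the line \cite{FF,FKK}.

\begin{lemma}\label{holonomic}
Let $R=\C[u_1,\dots,u_n]$. For arbitrary $\varphi_k\in R$ put
$$D_k=\sum_{a=1}^n u_a^{k+1}\frac{\partial}{\partial u_a}+\varphi_k .$$
Then $R/\sum_{k\ge3}D_kR$ is finite-dimensional.
\end{lemma}

\begin{proof}
Let $A_n$ be the Weyl algebra, and consider the right module $\mathcal M=A_n/\sum_{k\ge3}D_kA_n$. Its characteristic variety lies in
$$\Big\{(u,\eta)\in T^*\C^n\ :\ \sum_a u_a^{k+1}\eta_a=0\ \text{ for all } k\ge3\Big\}.$$
Stratify $\C^n$ according to which coordinates vanish and which coincide. A stratum on which the coordinates take exactly $d$ distinct nonzero values has dimension $d$. At each of its points, the Vandermonde determinant shows that the equations impose $d$ independent linear conditions on $\eta$. So the characteristic variety has dimension at most $n$, and $\mathcal M$ is holonomic. By Bernstein's theorem \cite[Theorem 3.2.3]{HTT}, its direct image to a point has finite-dimensional cohomology. The cohomology in degree zero is $\mathcal M\otimes_{A_n}R=R/\sum_k D_kR$.
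\end{proof}

\begin{theorem}\label{c2}
If $\W$ is simple, then it is $C_2$-cofinite.
\end{theorem}

\begin{proof}
Let $\Omega\subset\W$ be the orthogonal complement of $C_2(\W)$ for the form of Lemma \ref{selfdual}. It is graded by weight and by momentum, and we must show that $\dim\Omega<\infty$.

The space $C_2(\W)$ contains $b_{-n}\W$ for all $b\in\W$ and $n\ge2$. If $b$ is quasi-primary, the adjoint of $b_{-n}$ is $\pm b_{2\wt b-2+n}$. Therefore
\begin{equation}\label{pole}
Y(b,z)\psi\in z^{-2\wt b}\,V[[z]]\qquad(\psi\in\Omega,\ b\in\W\text{ quasi-primary}).
\end{equation}
In particular, $L(k)\Omega=0$ for $k\ge3$.

\emph{Step 1: only finitely many momenta occur in $\Omega$.}
Let $b=P_1e^\gamma$ and $\psi=Pe^\mu$ be nonzero vectors of $V$, where $P_1,P\in M(1)$. Then
$$Y(b,z)\psi=\pm z^{\la\gamma,\mu\ra}E^-(\gamma,z)\Psi(z)e^{\gamma+\mu},\qquad \Psi(z)\in M(1)((z)).$$
Here $\Psi(z)$ is obtained by applying to $E^+(\gamma,z)P$ the normally ordered field of $P_1$, with $h(0)$ replaced by $\la h,\mu\ra$.

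Regard $M(1)$ as the polynomial ring in the $h_a(-n)$, each of degree one. The part of $\Psi(z)$ of degree $\deg P_1+\deg P$ comes from creation operators only. It is a power series in $z$, and its constant term is the product of the leading forms of $P_1$ and $P$. So the coefficient of $z^0$ in $\Psi(z)$ is nonzero. Since $E^-(\gamma,z)=1+O(z)$, the lowest power of $z$ in $Y(b,z)\psi$ is at most $\la\gamma,\mu\ra$.

If $\psi\in\Omega$ and $b\in\W$ is quasi-primary, then \eqref{pole} gives $\la\gamma,\mu\ra\ge-2\wt b$. By Lemma \ref{selfdual}, all the spaces $\W^{\pm\gamma_j}$ are nonzero. A vector of lowest weight in any of them is quasi-primary. Hence each $\la\gamma_j,\mu\ra$ is bounded above and below, which leaves finitely many $\mu\in L$.

\emph{Step 2: each $\Omega\cap F_\mu$ is finite-dimensional.}
Let $S$ be the polynomial algebra in the annihilation operators $h_a(n)$, $n>0$. A vector $P\in M(1)$ is determined by the functional
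$$\theta_P:S\longrightarrow\C,\qquad \theta_P(f)=\text{the constant term of } fP .$$
Write $E^+(\gamma_j,z)=1+\sum_{n\ge1}s_{j,n}z^{-n}$. The elements $s_{j,n}$ freely generate $S$.

Apply \eqref{pole} with $b=e^{\gamma_j}$, and cancel the invertible series $E^-(\gamma_j,z)$. We obtain an integer $m\ge1$, depending only on $\mu$, such that $s_{j,n}P=0$ whenever $n>m$ and $Pe^\mu\in\Omega$. Thus $\theta_P$ factors through $S/(s_{j,n}:n>m)$. Let $R$ be the polynomial ring in variables $u_{j,a}$, where $1\le j\le\ell$ and $1\le a\le m$. The homomorphism
$$S\longrightarrow R,\qquad \gamma_j(n)\longmapsto\sum_a u_{j,a}^n,$$
sends $E^+(\gamma_j,z)$ to $\prod_a(1-u_{j,a}/z)$. It identifies this quotient of $S$ with the ring of invariants $R^G$, where $G$ is the product of $\ell$ symmetric groups on $m$ letters.

For $k>0$, the operator $L(k)$ acts on $F_\mu$ as
$$L(k)=\sum_{n>0}\sum_a h_a(-n)h_a(n+k)+\varphi_k,\qquad\varphi_k\in S.$$
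Moving the creation operators to the left gives
$$\theta_{L(k)P}(f)=\theta_P(\partial_kf+\varphi_kf),$$
where $\partial_k$ is the derivation $h(n)\mapsto nh(n+k)$ of $S$. Under $S\to R$, this derivation corresponds to $\sum u_{j,a}^{k+1}\partial/\partial u_{j,a}$. So $\partial_k+\varphi_k$ corresponds to a $G$-invariant operator $D_k$ of the form considered in Lemma \ref{holonomic}.

Since $L(k)\Omega=0$ for $k\ge3$, the space $\Omega\cap F_\mu$ embeds in the dual of $R^G/\sum_{k\ge3}D_kR^G$. By averaging over $G$, this quotient embeds in $R/\sum_{k\ge3}D_kR$, which is finite-dimensional.
\end{proof}

\section{The Feigin--Tipunin vertex algebras $\W(\Phi)$}\label{sec-simple}

Let $\Phi$ be a finite reduced root system, with simple roots $\alpha_1,\dots,\alpha_r$ and simple reflections $s_i$. We scale it so that
$$\la\alpha_i,\alpha_i\ra=2p_i,\qquad p_i\in\Z_{\ge2}.$$
Then $L=\Z\Phi$ is an even lattice. Take $\beta_i=-\alpha_i/p_i=-\alpha_i^\vee$. We find $\la\varrho,\alpha_i\ra=p_i-1$, so $\varrho\in L^\circ$. Denote the resulting algebra $\W$ by $\W(\Phi)$. If $L=\sqrt p\,Q$ for a simply laced root lattice $Q$, this is the algebra $\W(p)_Q$ of \cite{FT}. In rank one it is the triplet algebra. By \eqref{cone}, $e^\gamma$ lies in $\W(\Phi)$ exactly when $\gamma\in L$ is antidominant.

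\begin{theorem}\label{simple}
The vertex operator algebra $\W(\Phi)$ is simple.
\end{theorem}

We shall show that every nonzero graded ideal contains some $e^\gamma$, and that the ideal generated by any $e^\gamma\in\W$ contains the vacuum.

\begin{lemma}\label{ideal}
Every nonzero $L$-graded ideal $J$ of $\W$ contains $e^\gamma$ for some $\gamma\in L$.
\end{lemma}

\begin{proof}
Choose a nonzero homogeneous vector $Pe^\mu\in J$. Choose $d$ so that $P$ involves only the $h(-k)$ with $k\le d$. Let $\delta_1,\dots,\delta_n$ be a list in which each $\gamma_j$ occurs $d$ times, and put $\gamma=\mu+\sum_a\delta_a$. By \eqref{vo}, the coefficient of $e^\gamma$ in $Y(e^{\delta_1},z_1)\cdots Y(e^{\delta_n},z_n)Pe^\mu$ is
$$\pm\prod_{a<b}(z_a-z_b)^{\la\delta_a,\delta_b\ra}\prod_az_a^{\la\delta_a,\mu\ra}\cdot P\big|_{h(-k)\,\mapsto\,-\sum_a\la h,\delta_a\ra z_a^{-k}} .$$
This is nonzero, because the first $d$ power sums in $d$ variables are algebraically independent. So $J\cap F_\gamma$ contains a homogeneous vector with a nonzero component along $e^\gamma$. Such a vector is a multiple of $e^\gamma$.
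\end{proof}

Let $Q_j=e^{\alpha_j}_0$ be the long screening operators. They preserve $\W$. Indeed, $[Q_j,\widetilde Q_i]=(Q_je^{\beta_i})_0$. For $j\ne i$ we have $Q_je^{\beta_i}=0$, since $\la\alpha_j,\beta_i\ra\ge0$. For $j=i$ the vector $Q_ie^{\beta_i}$ is a multiple of $L(-1)e^{\alpha_i+\beta_i}$, whose zero mode vanishes.

Fix $i$, and write $\alpha=\alpha_i$ and $p=p_i$. The decomposition $\h=\C\alpha\oplus\alpha^\perp$ expresses each Fock space as a tensor product. Up to nonzero constants, $Q_i$ and $\widetilde Q_i$ act on the first factor only. There they are the two screening operators for the Virasoro algebra $Vir$ of $\W(p)$. We use the following facts about the rank one Fock spaces $F_{-n\alpha/2}$, $n\ge0$, from \cite{AM1,AM4} (see also \cite{NT}):
\begin{gather}
Q_i^ke^{-n\alpha/2}\ne0\iff k\le n,\label{r1}\\
\Ker\widetilde Q_i\cap F_{-n\alpha/2}=\bigoplus_{j\ge0}U(Vir)\,Q_i^je^{-(n+2j)\alpha/2}.\label{r2}
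\end{gather}
The summands in \eqref{r2} are irreducible and pairwise non-isomorphic. By \eqref{r1}, the operator $Q_i^{n+1}$ kills only the summand with $j=0$. Hence
\begin{equation}\label{r3}
\Ker\widetilde Q_i\cap\Ker Q_i^{n+1}\cap F_{-n\alpha/2}=U(Vir)\,e^{-n\alpha/2}.
\end{equation}

For $b=Pe^\gamma$ and $\mu\in\h$, let $C_b(\mu)$ be the value of $P$ under the substitution
$$h(-k)\longmapsto(-1)^{k-1}\la h,\mu\ra .$$
This is the coefficient of $e^{\gamma+\mu}$ in $\mathcal Y(b,1)e^\mu$, where $\mathcal Y$ is the standard intertwining operator between Fock spaces.

\begin{lemma}\label{reflect}
Let $b\in\W^\gamma$, where $\la\gamma,\alpha^\vee\ra=-n\le0$, and assume that $Q_i^{n+1}b=0$. There is a constant $\kappa\ne0$ such that, for all $\mu\in\h$ and with $t=\la\alpha,\mu-\varrho\ra$,
$$C_{Q_i^nb}(\mu)=\kappa\prod_{j=0}^{n-1}\prod_{s=1}^{p-1}(t+jp+s)\cdot C_b\big(\varrho+s_i(\mu-\varrho)\big).$$
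\end{lemma}

\begin{proof}
Put $\mu'=\varrho+s_i(\mu-\varrho)$. The tensor factor belonging to $\alpha^\perp$ contributes equally to both sides. By \eqref{r3}, we may therefore work in rank one and take $b\in U(Vir)e^{-n\alpha/2}$. For homogeneous $u$ of momentum $\delta$, the Virasoro commutation relations give
$$C_{L(-k)u}(\mu)=(-1)^k\big(\wt u+k\wt e^\mu-\wt e^{\mu+\delta}\big)C_u(\mu),\qquad k\ge1.$$
We have $\wt e^\mu=\wt e^{\mu'}$ and $\wt e^{\mu+n\alpha/2}=\wt e^{\mu'-n\alpha/2}$, and $Q_i$ commutes with $Vir$. So the functionals $b\mapsto C_{Q_i^nb}(\mu)$ and $b\mapsto C_b(\mu')$ satisfy the same recursion.

It remains to treat $b=e^{-n\alpha/2}$, for which $C_b=1$. By \eqref{vo},
$$C_{Q_i^nb}(\mu)=\pm\Res_{x_1}\cdots\Res_{x_n}\prod_{a<a'}(x_a-x_{a'})^{2p}\prod_ax_a^{-np}(1+x_a)^{t+p-1}.$$
Up to sign, this is the constant term of
$$\prod_a(1-x_a)^t(1-x_a^{-1})^{p-1}\prod_{a\ne a'}(1-x_a/x_{a'})^p .$$
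For $t\in\Z_{\ge0}$, the Morris identity \cite{Mo} evaluates the constant term as
$$\prod_{j=0}^{n-1}\frac{(t+p-1+jp)!\,((j+1)p)!}{(t+jp)!\,(p-1+jp)!\,p!}.$$
This proves the formula for such $t$. Both sides are polynomials in $t$, so it holds in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Let $w_0$ be the longest element of the Weyl group. By Lemmas \ref{selfdual} and \ref{ideal}, it is enough to show that, for each dominant $\lambda\in L$, the ideal generated by $e^{w_0\lambda}$ contains $\vac$.

We have $(\operatorname{ad}Q_i)^kQ_j=(Q_i^ke^{\alpha_j})_0$. So \eqref{r1} shows that the $Q_i$ satisfy the Serre relations of $\Phi$. It also gives $Q_i^{\la\lambda,\alpha_i^\vee\ra+1}e^{-\lambda}=0$. These are the defining relations, over the positive nilpotent subalgebra, of the finite-dimensional irreducible module with lowest weight $-\lambda$. Consequently every nonzero vector obtained from $e^{-\lambda}$ by applying the $Q_i$ has momentum of length at most $|\lambda|$.

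Take a reduced expression $w_0=s_{i_N}\cdots s_{i_1}$, and put $w_k=s_{i_k}\cdots s_{i_1}$ for $k\ge1$. Let $\theta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. This is a positive root, so $n_k=\la\lambda,\theta_k^\vee\ra\ge0$. Define
$$b_0=e^{-\lambda},\qquad b_k=Q_{i_k}^{n_k}b_{k-1}\in\W^{-w_k\lambda}.$$
The vector $-w_k\lambda+\alpha_{i_k}$ is longer than $\lambda$, so $Q_{i_k}^{n_k+1}b_{k-1}=0$.

Put $\mu_0=\lambda+2\varrho$ and $\mu_k=\varrho+w_k(\lambda+\varrho)$ for $k\geq1$. Apply Lemma \ref{reflect} to $b_{k-1}$ at $\mu=\mu_k$. The reflected point is $\mu_{k-1}$. Since $\varrho$ is dominant, we have, with $p=p_{i_k}$,
$$t=-\la\theta_k,\lambda+\varrho\ra\le-pn_k .$$
Every factor $t+jp+s$ in the lemma is then at most $-1$. Since $C_{b_0}=1$, induction gives $C_{b_N}(\mu_N)\ne0$.

The map $-w_0$ permutes the simple roots and preserves their lengths. Hence $w_0\varrho=-\varrho$ and $\mu_N=w_0\lambda$. We have shown that $\vac$ occurs with a nonzero coefficient in $Y(b_N,z)e^{w_0\lambda}$. As $b_N$ is homogeneous, one of its modes sends $e^{w_0\lambda}$ to a nonzero multiple of $\vac$.
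\end{proof}

For $\W(\Phi)$ the braiding $(q_{ij})$ is of finite Cartan type, with root system $\Phi^\vee$. The algebra $\Ni$ is the positive part of the corresponding small quantum group, and $\YD(\cP)$ is the representation category of the quasi-Hopf small quantum group as defined in \cite{CLR,Le2}. For $L=\sqrt p\,Q$ its parameter is $q=e^{\pi\ii/p}$. Theorems \ref{main} and \ref{simple} give the following.

\begin{corollary}\label{FTcor}
Every $\W(\Phi)$ is $C_2$-cofinite. Its indecomposable projective modules are direct summands of the modules \eqref{words}, and its module category is braided equivalent to that of the quasi-Hopf small quantum group. In particular, this holds for $\W(p)_Q$ for every simply laced $Q$ and every $p\ge2$.
\end{corollary}

\section{Projective $\W$-modules and the Nichols algebra $\Ni$}\label{sec-cat}

We return to the setting of Section \ref{sec-setup}, with $\W$ simple, and prove parts (ii)--(iv) of Theorem \ref{main}. Part (i) allows us to use the following results.

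\begin{itemize}
\item[(A)] The grading-restricted generalized modules for a simple, $\Z_{\ge0}$-graded, self-dual, $C_2$-cofinite vertex operator algebra form a modular tensor category, not necessarily semisimple \cite[Theorem 4.5]{Mc}. Thus $\cC$ is a finite tensor category with nondegenerate braiding.
\item[(B)] A simple algebra in a finite tensor category is exact \cite{CSZ}. For a commutative simple algebra $V$ in a nondegenerate braided finite tensor category $\cC$, the category $\cB$ of $V$-modules in $\cC$ is a finite tensor category. If $\cP$ is its subcategory of local modules, then its Drinfeld center is
$$\cZ(\cB)\cong\cC\boxtimes\cP^{\rm rev}$$
(see \cite{SY} and \cite[Section 3]{CLR}). Here $X\in\cC$ corresponds to the free module $F(X)=X\boxtimes V$, with the half-braiding induced by $c_{X,-}$. An object $M\in\cP$ corresponds to $M$, with the half-braiding $c_{-,M}^{-1}$.
\end{itemize}

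In (B) we let $V$ act on the right of $T\in\cB$ through $c_{T,V}$. With this convention, $c_{T,M}$ descends to an isomorphism $T\otimes M\to M\otimes T$ for all $M\in\cP$. Recall that in a finite tensor category the tensor product is exact, and projective and injective objects coincide \cite{EGNO}.

We first determine the category generated by the $E_i$. Reconstruction from an associated graded functor, followed by Angiono's theorem, is the strategy of \cite{CLR,Le2}. We carry it out for graded objects, where that functor is easily seen to be exact.

A \emph{grading} of $X\in\cB$ is a decomposition $X=\bigoplus_{\gamma\in L}X^\gamma$ such that the coefficients of $Y_X(a,z)$ have degree $\gamma$ for $a\in F_\gamma$. Gradings of $\W$-modules are defined in the same way. A grading gives an action of the torus $\mathbb T=\Hom(L,\C^\times)$.

Let $X,X'$ be graded $\W$-modules, and let $\mathcal Y$ be the universal intertwining operator into $X\boxtimes X'$. For $\tau\in\mathbb T$, the universal property gives an operator $\tau$ on $X\boxtimes X'$ with
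$$\tau\,\mathcal Y(x,z)x'=\mathcal Y(\tau x,z)\tau x'.$$
The coefficients of the series $\mathcal Y(x,z)x'$ span $X\boxtimes X'$. For homogeneous $x,x'$ they are eigenvectors of $\mathbb T$, so $X\boxtimes X'$ is graded. The associativity and braiding isomorphisms are defined through these coefficients, and so they preserve degrees. The grading descends to tensor products over $V$. Thus the graded objects of $\cB$, with morphisms of degree zero, form an abelian monoidal category $\widehat\cB$. The forgetful functor $U:\widehat\cB\to\cB$ is exact, faithful and monoidal.

For $\lambda\in L^\circ$, let $\widehat V_\lambda$ be $V_\lambda$ with $F_{\lambda+\gamma}$ placed in degree $\gamma$. On a graded object of $\cP$, the operators $h(0)-\la h,\deg\ra$ commute with $V$. Their joint eigenspaces decompose the object into a direct sum of the $\widehat V_\lambda$. So the graded objects of $\cP$ form a semisimple pointed braided category $\widehat\cP$, with group $L^\circ$ and quadratic form $e^{\pi\ii\la\lambda,\lambda\ra}$. Such a category is determined by its quadratic form \cite{JS}. We identify $\widehat\cP$ with the category of finite-dimensional $L^\circ$-graded vector spaces, with trivial associator and braiding $e^{\pi\ii\la\lambda,\mu\ra}$.

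The module $E_i$ is graded, as an extension of $\widehat V_0$ by $\widehat V_{\beta_i}$. Let $\widehat\cD\subset\widehat\cB$ be the full subcategory of subquotients of finite direct sums of tensor products of the $E_i$ and the $\widehat V_\lambda$.

\begin{proposition}\label{tannaka}
The monoidal category $\widehat\cD$ is equivalent to the category of finite-dimensional comodules over a bosonization $K=H\#\C[L^\circ]$. Here $H$ is a connected $\Z_{\ge0}^r$-graded braided Hopf algebra, generated by nonzero primitive elements $x_1,\dots,x_r$ with braiding matrix $(q_{ij})$. In particular, $\widehat\cD$ is rigid.
\end{proposition}

\begin{proof}
Choose a linear map $\hgt:L^\circ\to\mathbb Q$ with $\hgt\beta_i=1$ for all $i$. Call a finite decreasing filtration $(X_{\ge s})_{s\in\mathbb Q}$ of $X\in\widehat\cB$ \emph{good} if each $X_{\ge s}/X_{>s}$ is a direct sum of objects $\widehat V_\lambda$ with $\hgt\lambda=s$. Comparing composition factors, we see that morphisms preserve good filtrations. In particular, a good filtration is unique. Good filtrations pass to subobjects, quotients, direct sums and tensor products, and each $E_i$ has one. Hence
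$$\gr:\widehat\cD\longrightarrow\widehat\cP$$
is an exact faithful monoidal functor which is the identity on $\widehat\cP$. By naturality, $\gr(c_{X,M})=c_{\gr X,M}$ for $M\in\widehat\cP$.

Forgetting the $L^\circ$-grading turns $\gr$ into a fiber functor. Tannaka reconstruction \cite[Section 5.4]{EGNO} identifies $\widehat\cD$ with the finite-dimensional right comodules over a bialgebra $K$. The grading corresponds to a bialgebra map $\pi:K\to\C[L^\circ]$. The objects $\widehat V_\lambda$ give group-like elements $g_\lambda\in K$, which split $\pi$. In a basis $u_0,u_1$ of $\gr E_i$, of degrees $0$ and $\beta_i$, the coaction has the form
$$u_0\mapsto u_0\otimes1+u_1\otimes x_i,\qquad u_1\mapsto u_1\otimes g_{\beta_i}.$$
Here $\pi(x_i)=0$, and $x_i\ne0$ by Proposition \ref{Ei}. Coassociativity, and the fact that $\gr(c_{E_i,\widehat V_\lambda})$ is a comodule map, give
\begin{equation}\label{hopf}
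\Delta_K(x_i)=x_i\otimes1+g_{\beta_i}\otimes x_i,\qquad g_\lambda x_i=e^{\pi\ii\la\lambda,\beta_i\ra}x_ig_\lambda .
\end{equation}

By the definition of $\widehat\cD$, the matrix coefficients $x_i$ and $g_\lambda$ generate $K$. The left and right coactions of $\C[L^\circ]$ make $K$ bigraded, with $x_i$ in degree $(\beta_i,0)$ and $g_\lambda$ in degree $(\lambda,\lambda)$. Therefore $K=H\#\C[L^\circ]$, where $H$ is the subalgebra generated by the $x_i$. Since the $\beta_i$ are linearly independent, $H$ is $\Z_{\ge0}^r$-graded and connected. It follows that $H$ and $K$ have bijective antipodes.
\end{proof}

The next proposition is the point at which we use that $\W$ is the \emph{whole} kernel of the screenings. Its proof is modelled on the correspondence between tensor subcategories and subalgebras of a Lagrangian algebra, which is known for fusion categories \cite{DMNO}.

\begin{proposition}\label{generate}
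Every object of $\cB$ is a subquotient of $UX$ for some $X\in\widehat\cD$.
\end{proposition}

\begin{proof}
Let $\cD\subset\cB$ be the full subcategory of such subquotients. By Proposition \ref{tannaka}, it is a tensor subcategory. Let $\cZ_\cD(\cB)$ be the category of objects of $\cB$ equipped with a half-braiding against the objects of $\cD$. It is the dual of $\cD\boxtimes\cB^{\rm op}$ with respect to the exact module category $\cB$. In the same way, $\cZ(\cB)$ is the dual of $\cB\boxtimes\cB^{\rm op}$.

Passing to the dual category preserves Frobenius--Perron dimension, and it turns an inclusion into a surjective functor \cite[Sections 7.16 and 7.17]{EGNO}. So the forgetful functor $\cZ(\cB)\to\cZ_\cD(\cB)$ is surjective. By \cite[Lemma 6.2.4]{EGNO}, its right adjoint $\mathsf R$ satisfies
\begin{equation}\label{fp}
\FPdim \mathsf R(V)=\frac{\FPdim\cZ(\cB)}{\FPdim\cZ_\cD(\cB)}=\frac{\FPdim\cB}{\FPdim\cD}.
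\end{equation}

Let $Z\in\cZ(\cB)$, and let $f:Z\to V$ be a nonzero morphism in $\cZ_\cD(\cB)$. We claim that $f$ is a morphism in $\cZ(\cB)$. By (B), we may assume that $Z=F(X)\otimes V_\lambda$ with $X\in\cC$.

First test $f$ against $V_\mu$. The half-braiding of $Z$ against $V_\mu$ is $e^{-2\pi\ii\la\lambda,\mu\ra}c_{Z,V_\mu}$. On the other hand, $f$ commutes with $c_{-,V_\mu}$ by naturality. Hence $\la\lambda,\mu\ra\in\Z$ for all $\mu\in L^\circ$. This means that $\lambda\in L$ and $Z=F(X)$, so $f$ is induced by a $\W$-module map $f_0:X\to V$.

Now test $f$ against $E_i$. Let $m_i:V\boxtimes E_i\to E_i$ be the action map. Compatibility with the half-braiding reads
$$m_i\circ c_{E_i,V}\circ c_{V,E_i}\circ(f_0\boxtimes\mathrm{id})=m_i\circ(f_0\boxtimes\mathrm{id}).$$
The double braiding acts on intertwining operators by $z\mapsto e^{2\pi\ii}z$. So $Y_{E_i}(a,z)$ is single-valued for every $a\in f_0(X)$. By Proposition \ref{Ei}, $\widetilde Q_if_0=0$ for all $i$. Thus $f_0$ factors through $\W$, the unit object of $\cC$. Then $f$ is the image under $F$ of a morphism of $\cC$, which proves the claim.

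The claim and Yoneda's lemma give $\mathsf R(V)\cong V$. By \eqref{fp}, $\FPdim\cD=\FPdim\cB$, and so $\cD=\cB$ by \cite[Proposition 6.3.3]{EGNO}.
\end{proof}

An injective object of $\cB$ is also projective. It is therefore a direct summand of any object of which it is a subquotient. Hence
\begin{equation}\label{summand}
\parbox{0.8\textwidth}{every injective object of $\cB$ is a direct summand of a finite direct sum of the objects \eqref{words}.}
\end{equation}

Let $I_\lambda$ be the part of $K$ of left degree $\lambda$. It is the injective hull of $\widehat V_\lambda$ among all $K$-comodules, and $\dim I_\lambda=\dim H$.

\begin{proposition}\label{nichols}
The algebra $H$ is finite-dimensional, and it is the Nichols algebra of $(q_{ij})$. The object $UI_\lambda$ is the injective hull of $V_\lambda$ in $\cB$.
\end{proposition}

\begin{proof}
Let $J_\lambda$ be the injective hull of $V_\lambda$ in $\cB$. Let $X\subset I_\lambda$ be a nonzero finite-dimensional subcomodule. The socle of $UX$ lies in $\cP$, and it is stable under $\mathbb T$. So it is a semisimple graded subobject of $X$, and it must equal $\widehat V_\lambda$. Hence $UX$ embeds in $J_\lambda$, and $\dim X$ is at most the length of $J_\lambda$. It follows that $\dim H<\infty$ and $UI_\lambda\subset J_\lambda$.

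Every object of $\widehat\cD$ embeds in a finite direct sum of the $I_\mu$. By \eqref{summand}, $J_\lambda$ is therefore a direct summand of a sum of the objects $UI_\mu$. These have simple socles, so $J_\lambda\cong UI_\mu$ for some $\mu$. Thus $J_\lambda$ has length $\dim H$, and $J_\lambda=UI_\lambda$.

Finally, the $q_{ij}$ are roots of unity, so $H$ can be realized in the category of Yetter--Drinfeld modules over a finite abelian group. Angiono's theorem \cite{An} states that a finite-dimensional connected graded Hopf algebra in such a category is a Nichols algebra if it is generated in degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)--(iv)]
(ii) The matrix $(q_{ij})$ is symmetric, so the graded dual of $H$ is again the Nichols algebra of $(q_{ij})$. A $K$-comodule is thus an $L^\circ$-graded space with operators $S_i$ of degree $\beta_i$, dual to the $x_i$, which satisfy the relations of $\Ni$. By \eqref{hopf}, they act on tensor products by
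$$S_i(u\otimes u')=S_iu\otimes u'+e^{\pi\ii\la\beta_i,\deg u\ra}u\otimes S_iu'.$$
So $\gr$ gives a monoidal equivalence $\widehat\cD\cong\Ni\text{-mod}(\widehat\cP)$, which preserves the maps $c_{X,M}$ for $M\in\widehat\cP$.

It remains to remove the gradings. Let $U':\widehat\cD\to\Ni\text{-mod}(\cP)$ be this equivalence followed by the forgetful functor. For $\gamma\in L$, tensoring with $\widehat V_\gamma$ only shifts the grading. Decomposing a morphism into its homogeneous components, we obtain
$$\Hom_\cB(UX,UX')\ \cong\ \bigoplus_{\gamma\in L}\Hom_{\widehat\cD}(X,\widehat V_\gamma\otimes X')\ \cong\ \Hom(U'X,U'X').$$
On both sides, compositions and tensor products of morphisms are given by the same formulas in the middle term. These formulas involve only the monoidal structure of $\widehat\cD$, the isomorphisms $\widehat V_\gamma\otimes\widehat V_{\gamma'}\cong\widehat V_{\gamma+\gamma'}$ in $\widehat\cP$, and the maps $c_{X,\widehat V_\gamma}$. Hence $UX\mapsto U'X$ is a monoidal equivalence between full subcategories of $\cB$ and of $\Ni\text{-mod}(\cP)$.

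The object $U'I_\lambda$ is the $\Ni$-module coinduced from $V_\lambda$. By Proposition \ref{nichols}, our equivalence therefore matches the injective objects of the two categories, which are also their projective objects. Using projective presentations and exactness of the tensor products, it extends to a tensor equivalence $\cB\cong\Ni\text{-mod}(\cP)$. Its inverse has the properties stated in (ii). By naturality, it preserves $c_{T,M}$ for all $T\in\cB$ and $M\in\cP$.

(iii) Any $X\in\cC$ embeds as a $\W$-module in $F(X)$, and $F(X)$ embeds in an injective object of $\cB$. By \eqref{summand}, $X$ embeds in a finite direct sum of the modules \eqref{words}. If $X$ is projective, then it is injective, and this embedding splits. The Krull--Schmidt theorem gives the first assertion. The assertion about quotients follows because $\cC$ has enough projectives.

(iv) The braiding of $\cP$ is nondegenerate. So (B) identifies $\cC$ with the centralizer of $\cP^{\rm rev}$ in $\cZ(\cB)$. The equivalence in (ii) respects the half-braidings of the objects of $\cP$. It therefore identifies $\cC$ with the centralizer of $\cP^{\rm rev}$ in $\cZ(\Ni\text{-mod}(\cP))$. This centralizer is the relative center, which is $\YD(\cP)$ \cite{La,LW}.
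\end{proof}

\section{Jordan blocks of $L(0)$ for $\W(p)_Q$}

The Jordan blocks of $L(0)$ on $E_i$ have size at most two. We now determine how large they become on the fusion products \eqref{words}.

Let $\mathfrak g$ be a simply laced simple Lie algebra of rank $r$, with root lattice $Q$, Weyl vector $\rho$, Coxeter number $h^\vee$ and $N$ positive roots. In this section the roots are normalized by $(\alpha,\alpha)=2$, and $\W=\W(p)_Q$.

\begin{theorem}\label{jordan}
Let $p\ge h^\vee$. The largest size of a Jordan block of $L(0)$ on a module in $\Rep\W(p)_Q$ is $N+1$. It is attained on one of the modules \eqref{words}.
\end{theorem}

\begin{proof}
The second assertion follows from the first and Theorem \ref{main}(iii).

\emph{Lower bound.} We use modular invariance, as was done for $\W(p)$ in \cite{AM1}. The modular behavior of the higher rank characters was studied in \cite{BM}. Let $d(\nu)=\prod_{\alpha>0}(\nu,\alpha)/(\rho,\alpha)$. The character formula of \cite{FT,Su1}, valid for $p\ge h^\vee-1$, is
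$$\operatorname{ch}_\W(\tau)=\eta(\tau)^{-r}\sum_{\nu\in\rho+Q}d(\nu)\,e^{\pi\ii\tau p|\nu-\rho/p|^2}.$$
Put $\Lambda=\rho-\rho/p+Q$, and write $d(y+\rho/p)=\sum_{j=0}^Nd_j(y)$ with $d_j$ homogeneous of degree $j$. The polynomial $d_N=d$ is harmonic. The other $d_j$ are derivatives of $d$, so they are harmonic too. We have
$$\operatorname{ch}_\W=\eta^{-r}\sum_{j=0}^N\Theta_j,\qquad\Theta_j(\tau)=\sum_{y\in\Lambda}d_j(y)e^{\pi\ii\tau p|y|^2}.$$

Since $0<(\rho,\alpha)<p$ for $\alpha>0$, no point of $\Lambda$ has an integral inner product with a root. The Voronoi cell of $Q$ is defined by the inequalities $|(y,\alpha)|\le1$, so $\Lambda$ avoids its boundary. Hence $\Lambda$ has a unique shortest vector, and $d$ does not vanish on it. Therefore $\Theta_N\ne0$. Poisson summation for harmonic polynomials now gives
$$\operatorname{ch}_\W(-1/\tau)=\sum_{j=0}^N\tau^jf_j(\tau),\qquad f_N\ne0,$$
where the $f_j$ are series in a fractional power of $e^{2\pi\ii\tau}$.

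The algebra $\W$ is $C_2$-cofinite. By Miyamoto's theorem \cite{Mi}, $\operatorname{ch}_\W(-1/\tau)$ is a linear combination of pseudo-traces of $e^{2\pi\ii\tau(L(0)-c/24)}$ on modules in $\cC$. The degree in $\tau$ of such a pseudo-trace is less than the size of the largest Jordan block of $L(0)$. So some block has size at least $N+1$.

\emph{Upper bound.} Let $\cU$ be the ribbon category of finite-dimensional weight modules for the unrolled restricted quantum group of $\mathfrak g$ at $q=e^{\pi\ii/p}$. Let $Z(\nu)$ be its Verma module of highest weight $(p-1)\rho+\nu$. We use the following standard facts \cite{GP,Ru}.
\begin{itemize}
\item $Z(\nu)$ is simple and projective if $\nu=0$, or if $(\nu,\alpha)\notin\Z$ for all roots $\alpha$. The twist acts on $Z(\nu)$ by $q^{|\nu|^2-(p-1)^2|\rho|^2}$.
\item The partial trace over $Z(\sigma)$ of the double braiding with $Z(\sigma)$ is a natural endomorphism $\Xi_\sigma$ of the identity functor. It acts on $Z(\nu)$ by the scalar
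$$q^{2(\sigma+(p-1)\rho,\nu)}\chi(\nu),\qquad\chi(\nu)=\prod_{\alpha>0}\ \sum_{j=0}^{p-1}q^{-2j(\alpha,\nu)}.$$
\end{itemize}

The modules in $\cU$ with integral weights form the category $\YD(\widehat\cP)$. Theorem \ref{main}(iv) gives a braided functor $\mathsf G$ from this category to $\cC$. It is the functor that forgets the grading of a module over a finite-dimensional $L$-graded algebra. So it preserves simple objects and projective objects, and every simple object of $\cC$ is in its image.

Put $St=\mathsf G Z(0)$. Every $X\in\cC$ is a quotient of $St\boxtimes St^*\boxtimes X$, and tensoring with the projective object $St$ splits exact sequences. So it suffices to bound the Jordan blocks on $\mathsf G(Z(0)\otimes T)$, where $T$ is simple with integral weights. On this module, $e^{2\pi\ii L(0)}$ is a scalar multiple of the double braiding.

Let $m(t)$ be the double braiding on $Z(t\rho)\otimes T$. These modules are realized on a fixed vector space, on which $m(t)$ and the operators $\Xi_\sigma$ depend holomorphically on $t$. For small $t\ne0$, the Verma flag splits:
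$$Z(t\rho)\otimes T\cong\bigoplus_\mu Z(\mu+t\rho)^{\oplus\dim T_\mu}.$$
Let $e_\mu(t)$ be the projections onto the isotypic components. By the formula for the twist, $m(t)=\sum_\mu m_\mu(t)e_\mu(t)$ with entire functions $m_\mu$.

The functions $\sigma\mapsto q^{2(\sigma+(p-1)\rho,\mu)}$, for distinct $\mu$, are linearly independent. Hence $\chi(\mu+t\rho)e_\mu(t)$ is a finite linear combination, with constant coefficients, of the operators $q^{-2t(\sigma+(p-1)\rho,\rho)}\Xi_\sigma$. It is therefore holomorphic at $t=0$. Each of the $N$ factors of $\chi(\mu+t\rho)$ vanishes to order at most one at $t=0$. So $e_\mu(t)=O(t^{-N})$.

Let $f$ be the monic polynomial with simple roots whose roots are the distinct numbers among the $m_\mu(0)$. Then
$$f(m(t))^{N+1}=\sum_\mu f(m_\mu(t))^{N+1}e_\mu(t)=O(t).$$
Thus $f(m(0))^{N+1}=0$, and all Jordan blocks have size at most $N+1$.
\end{proof}

\begin{remark}
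For $\mathfrak g=\mathfrak{sl}_2$ we recover the value two, which was conjectured in \cite{AM1} and follows from \cite{NT}. For $\mathfrak{sl}_n$ and $p\ge n$ the value is $\binom n2+1$. We have not determined it for $p<h^\vee$.
\end{remark}

\end{document}
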